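\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\ind{\operatorname{ind}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\title{Abelian integrals are locally Chebyshev\\ with bounded accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the limit cycles of a perturbed plane Hamiltonian system $dH=\varepsilon\omega$, where $H$ and $\omega$ have arbitrary degrees and $H$ is semi-weighted homogeneous. This class contains the generic polynomials of each degree and all Hamiltonians $\frac12y^2+U(x)$ with $\deg U\ge2$.

We prove that every oval and every nondegenerate center has a neighborhood, \emph{independent of the degree of $\omega$}, in which the number of zeroes of the Abelian integrals equals the dimension of their space up to a bounded error. The size of the neighborhood is a fixed fraction of the distance to the other critical values. This answers the local form of Arnold's question on the Chebyshev property, in every genus. The result follows from an extension of Shidlovskii's lemma from a point to a disc, valid for any linear differential system with rational coefficients.
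\end{abstract}

\section{Introduction}

Let $H$ be a real polynomial in two variables and let $\delta(h)\subset\{H=h\}$, $h\in\Sigma$, be a continuous family of ovals. We perturb the Hamiltonian system by a polynomial one-form,
\begin{equation}\label{per}
dH=\varepsilon\omega .
\end{equation}
The displacement map equals $\varepsilon I(h)+O(\varepsilon^2)$, where
$$I(h)=\oint_{\delta(h)}\omega .$$
If $I\not\equiv0$, its zeroes bound the number of limit cycles born from the ovals. Zeroes are always counted with multiplicity.

Give $x$ and $dx$ one positive integer weight, and $y$ and $dy$ another. We assume that $H$ is \emph{semi-weighted homogeneous}, that is, its part of highest weighted degree has an isolated critical point. Denote by ${\cal A}_m$ the vector space of integrals of all forms of weighted degree at most $m$. By interpolation, some element of ${\cal A}_m$ has $\dim{\cal A}_m-1$ zeroes. The space is called \emph{Chebyshev with accuracy $\kappa$} if no nonzero element has more than $\dim{\cal A}_m-1+\kappa$ zeroes.

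Arnold asked to what extent spaces of Abelian integrals are Chebyshev \cite{arn}; see the discussion in \cite{gi03}. Petrov's method gives the property for several elliptic Hamiltonians \cite{pet,gav99}. For non-symmetric quartic potentials, Gavrilov and Iliev \cite{gi14} considered a space of dimension $3n+3$ and proved that it is Chebyshev inside the eight-loop. For the saddle-loop and the exterior of the eight-loop they obtained the bounds $4n+3$ and $4n+4$, which exceed the dimension by a quantity growing with $n$. They also showed that accuracy zero fails in the saddle-loop case, already near the center. It fails in genus two as well \cite{gi03}.

For general $H$, finiteness is due to Varchenko and Khovanskii, and the first explicit uniform bound to Binyamini, Novikov and Yakovenko \cite{bny}. The bound is linear in $m$ by a theorem of Petrov and Khovanskii, made effective in \cite{bd}. Dong, Liu and Sun \cite{dls} recently obtained the slope $18n^9$ for $\deg H=n+1$, while for generic $H$ the dimension grows only like $nm$.

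As far as we know, general estimates of the form ``dimension plus a constant'' have been available only for the multiplicity at one point, or at a fixed finite set of points. These are Shidlovskii's lemma \cite{shi}, its refinement by Bertrand and Beukers \cite{bb}, and the theorem of Marde\v si\'c \cite{mar}. They control the zeroes in a neighborhood which may shrink to the point as $m\to\infty$. We show that the neighborhood need not shrink.

\begin{theorem}\label{t1}
For each $\mu$ there is $\rho>0$ with the following property. Let $H$ be semi-weighted homogeneous, with $\mu$ complex critical points counted with multiplicity. Let $\delta(h_0)$ be an oval of the family, or a nondegenerate center to which the family shrinks. Suppose that $H$ has no critical value in $0<|h-h_0|<d$.

Then there is $\kappa$ such that, for all $m$, each nonzero $I\in{\cal A}_m$ has at most
$$\dim{\cal A}_m-1+\kappa$$
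zeroes in the complex disc $|h-h_0|\le\rho d$.
\end{theorem}

No assumption is made on the genus, on the monodromy, or on the reality of the critical values. The theorem determines the number of limit cycles up to a bounded error.

\begin{corollary}\label{c1}
Let $J=\Sigma\cap[h_0-\rho d,h_0+\rho d]$. Among the perturbations $(\ref{per})$ of weighted degree at most $m$ with $I\not\equiv0$, the maximal number of limit cycles born from the ovals $\delta(h)$, $h\in J$, is $\dim{\cal A}_m+O(1)$ as $m\to\infty$.
\end{corollary}

Hence any compact part of a period annulus, with or without its nondegenerate center, splits into finitely many pieces on which all the spaces ${\cal A}_m$ are Chebyshev with one and the same accuracy.

We deduce Theorem \ref{t1} from a statement about linear systems
\begin{equation}\label{sys}
\Delta(h)Y'=A(h)Y,\qquad Y=(Y_1,\dots,Y_r)^\top ,
\end{equation}
where $\Delta\not\equiv0$ is a polynomial and $A$ is a polynomial matrix. Put $q=\max(\deg\Delta-1,\deg A,0)$.

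\begin{theorem}\label{t2}
For each $r$ there is $\rho_r\in(0,1)$ with the following property. Suppose that $\Delta\ne0$ for $0<|h-h_0|<d$, and that either $\Delta(h_0)\neq0$ or $h_0$ is a regular singular point of $(\ref{sys})$. Let $Y$ be a solution holomorphic at $h_0$.

Then there is $\kappa$ such that, for all $m$, each nonzero function
$$f=p_1Y_1+\dots+p_rY_r,\qquad p_i\in\C[h],\quad \deg p_i\le m,$$
has at most $rm+\kappa$ zeroes in the disc $|h-h_0|\le\rho_rd$. If $\Delta(h_0)\ne0$ and $m$ is large enough, the number of these zeroes is at most
\begin{equation}\label{expl}
rm+\tfrac12\,q\,r(r-1)+r-1 .
\end{equation}
\end{theorem}

Theorem \ref{t2} also applies to Hamiltonians which are not semi-weighted homogeneous (Remark \ref{r1}). For the quartic Hamiltonians it gives the following.

\begin{corollary}\label{c2}
Let $H=\frac12y^2+\frac12x^2-\frac23x^3+\frac a4x^4$, $a\ne0,\frac89$, and $I_k=\oint_{\delta(h)}x^ky\,dx$. Consider the nonzero functions $p_0I_0+p_1I_1+p_2I_2$ with $\deg p_k\le n$. Each oval and each center has a fixed neighborhood in which they have at most $3n+O(1)$ zeroes. Except for at most three levels $h_0$, the bound is $3n+8$ for all large $n$.
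\end{corollary}

These results are local in $h$. They do not cover neighborhoods of separatrix polygons, and we do not claim that the accuracy is bounded on a whole annulus. In the zero-dimensional analogue of the problem, the global count can be much larger than the dimension \cite{bmnp}. Also, $\kappa$ depends on $H$ and $h_0$, so we do not improve the known bounds when $\omega$ and $H$ have comparable degrees.

The proof is a complex version of Rolle's theorem. The Wronskian of the space generated by $f$ has at most $rm+O(1)$ zeroes, as in Shidlovskii's lemma. We show that if $f$ has about $rm$ zeroes in a small disc, then the Wronskian inherits all but $O(1)$ of them. Counting zeroes through Wronskians goes back to Voorhoeve and van der Poorten \cite{vp}, and the use of all their minors at once appears in \cite{dls}. In those arguments the zeroes of the intermediate Wronskians are added to the count, which loses a multiple of $m$. Here they cancel exactly, because we use one contour on which the logarithmic derivative of $f$ dominates all the others. We find this contour by means of Tolsa's theorems on analytic capacity.

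Section 2 collects estimates of Wronskians. Section 3 reduces Theorem \ref{t1} to Theorem \ref{t2}, which is proved in Section 4. Section 5 gives the matching lower bound.

\section{Estimates of Wronskians}

We write $W(a_1,\dots,a_k)$ for the Wronskian, and put $W_k=W(a_1,\dots,a_k)$, $W_0=1$. We shall use the classical identity
\begin{equation}\label{jac}
\left(\frac{W(a_1,\dots,a_{k-1},a)}{W_k}\right)'=\frac{W_{k-1}\,W(a_1,\dots,a_k,a)}{W_k^2}.
\end{equation}
All families below have at most $r$ members. Unless stated otherwise, $C$ denotes positive constants which depend only on $r$.

\subsection{The minimum of the modulus}

Cartan's lemma \cite{lev} says that a monic polynomial of degree $n$ has modulus at least $(\epsilon/2e)^n$ outside finitely many discs whose radii add up to at most $\epsilon$.

Put $\|Q\|=\max_{|h|\le4}|Q|$. Apply the lemma to the roots of $Q$ in $|\zeta|\le8$, and use $|h-\zeta|\ge(|\zeta|+4)/3$ for the other roots. For $\deg Q\le N$ and $0<\epsilon<1$ we obtain
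\begin{equation}\label{car}
|Q(h)|\ge(\epsilon/24e)^N\|Q\|
\end{equation}
on $|h|\le4$, outside discs of total radius at most $\epsilon$.

\begin{lemma}\label{l1}
Let $\Omega$ be a bounded domain, $S\subset\Omega$ a compact set and $\epsilon>0$. Let $g$ be holomorphic in $\Omega$, with $|g|\le e^K$ and $\max_S|g|\ge e^{-K}$. Then, with $C=C(\Omega,S,\epsilon)$:

{\rm(i)} there are $n\le CK$ points $\zeta_j$, including all zeroes of $g$ in $S$, such that $\bigl|g'/g-\sum_j(z-\zeta_j)^{-1}\bigr|\le CK$ on $S$;

{\rm(ii)} $|g|\ge e^{-CK}$ on $S$, outside discs of total radius at most $\epsilon$.
\end{lemma}

\noindent{\bf Proof.}
The function $K-\log|g|$ is nonnegative and superharmonic, and is at most $2K$ at some $z_*\in S$. Take a domain $\Omega'$ with $S\subset\Omega'\Subset\Omega$, and let $\zeta_j$ be the zeroes of $g$ in $\Omega'$. If $G$ is the Green function of $\Omega$, then
$$K-\log|g|=\sum_jG(\cdot,\zeta_j)+u,$$
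where $u\ge0$ is harmonic in $\Omega'$.

Evaluation at $z_*$ gives $n\le CK$ and $u(z_*)\le2K$. By Harnack's inequality, $u$ and its gradient are at most $CK$ on $S$. The function $G(z,\zeta)+\log|z-\zeta|$ and its gradient are bounded on $S\times\Omega'$. This gives (i), and Cartan's lemma gives (ii). $\Box$

\medskip
In the middle of a long annulus the estimate (i) improves. For $0<t<e^{-10}$ put
$$L=\log(1/t),\qquad {\cal R}=\{t\le|h|\le2t\}.$$

\begin{lemma}\label{l2}
Let $g$ be holomorphic on $t^2\le|h|\le1$, with $|g|\le e^K$. Suppose that $|g(h_*)|\ge e^{-K}$ at a point with $t/2\le|h_*|\le3t$. Then there are $n\le CK/L$ points $\zeta_j$, including all zeroes of $g$ in ${\cal R}$, such that
$$\Bigl|\frac{hg'}{g}-\sum_j\frac h{h-\zeta_j}\Bigr|\le\frac{CK}L\quad\mbox{on }{\cal R}.$$
\end{lemma}

\noindent{\bf Proof.}
The function $\phi(x)=\max_{|h|=e^x}\log|g|$ is convex on $[-2L,0]$ and is at most $K$. At $x_*=\log|h_*|$ it is at least $-K$, and $x_*$ is at distance at least $L-2$ from both endpoints. By convexity, $\phi(x)-\phi(x_*)\le 6K/(L-2)$ for $|x-x_*|\le3$. Now apply Lemma \ref{l1}(i) to $e^{-\phi(x_*)}g(tz)$, with $\Omega=\{1/4<|z|<4\}$ and $S=\{1/2\le|z|\le3\}$. $\Box$

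\subsection{Wronskians of subfamilies}

\begin{lemma}\label{l3}
Let $a_1,\dots,a_k$ be holomorphic on a closed disc of radius at most $4$, and let $K\ge1$. Suppose that on the boundary circle $|W_k|\le\eta$, and $e^{-K}\le|W_j|\le e^K$ for $j<k$. Then some combination $a=a_k+\sum_{j<k}c_ja_j$ satisfies $|a|\le\eta e^{CK}$ in the disc.
\end{lemma}

\noindent{\bf Proof.}
For $k=1$ this is the maximum principle. For $k>1$ and $j<k$ put $\psi_j=W(a_1,\dots,a_{j-1},a)/W_j$. Fix a point $z_0$ of the circle. The equations $\psi_j(z_0)=0$ form a triangular system for the $c_j$, with unit diagonal, and we choose the $c_j$ to solve it. By (\ref{jac}),
$$\psi_{k-1}'=\frac{W_{k-2}W_k}{W_{k-1}^2},\qquad
\psi_j'=\frac{W_{j-1}W_{j+1}}{W_j^2}\,\psi_{j+1}\quad(j<k-1).$$
Successive integrations along the circle give $|\psi_1|\le\eta e^{CK}$ there. Since $a=W_1\psi_1$, the maximum principle completes the proof. $\Box$

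\begin{lemma}\label{l4}
Let $a_1,\dots,a_s$ be holomorphic and bounded by $e^K$ in $|z|<6$, where $K\ge1$. If $|W_s(0)|\ge e^{-K}$, then $\max_{|z|\le4}|W_k|\ge e^{-CK}$ for every $k\le s$.
\end{lemma}

\noindent{\bf Proof.}
Cauchy's estimates give $|W_j|\le e^{CK}$ in $|z|<5$. Assume the claim for all $j<k$. By Lemma \ref{l1}(ii), there is a circle about $0$, of radius between $3$ and $4$, on which $|W_j|\ge e^{-CK}$ for all $j<k$.

Apply Lemma \ref{l3} with $\eta=\max_{|z|\le4}|W_k|$. Replacing $a_k$ by the resulting combination does not change $W_s$. Cauchy's estimates at $0$ then give $e^{-K}\le\eta e^{CK}$. $\Box$

\subsection{The choice of a contour}

Let $\gamma$ denote analytic capacity. It is monotone. The capacity of a compact set is at most the total radius of any finite family of discs covering it, and the capacity of a continuum is at least a quarter of its diameter. We also need two theorems of Tolsa, in which the constants are absolute.
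\begin{itemize}
\item[(T1)] $\gamma(B_1\cup B_2)\le C(\gamma(B_1)+\gamma(B_2))$ for compact sets $B_1,B_2$.
\item[(T2)] For any points $\zeta_1,\dots,\zeta_n$, not necessarily distinct, and any $\lambda>0$, the set $\{h:|\sum_j(h-\zeta_j)^{-1}|\ge\lambda\}$, poles included, has capacity at most $Cn/\lambda$.
\end{itemize}
The first is proved in \cite{tol03}. The second is the weak type inequality for the capacity $\gamma_+$ from \cite{tol02}, combined with the inequality $\gamma\le C\gamma_+$ from \cite{tol03}. See also \cite{tol14}.

\begin{lemma}\label{l5}
There is $\epsilon_0=\epsilon_0(r)\in(0,1)$ with the following property. Let $B$ be the union of finitely many closed discs of total radius at most $\epsilon_0t$, and of at most $2r$ sets as in {\rm(T2)}, each with $n\le\epsilon_0\lambda t$. Then ${\cal R}\setminus B$ contains a piecewise smooth Jordan curve which surrounds the origin.
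\end{lemma}

\noindent{\bf Proof.}
By (T1) and (T2), $\gamma(B)\le C\epsilon_0t$, which is less than $t/4$ if $\epsilon_0$ is small. So no connected component of $B\cap{\cal R}$ meets both boundary circles of ${\cal R}$. It follows that $B\cap{\cal R}$ is a union of two disjoint compact sets, one missing the inner circle and the other missing the outer circle. Add to each set the circle which the other one misses. The two enlarged sets are disjoint and compact, so a polygon avoiding both of them separates the circles. $\Box$

\section{The Petrov module}

In this section we derive Theorem \ref{t1} and Corollary \ref{c2} from Theorem \ref{t2}.

Let $D$ be the weighted degree of $H$. By Gavrilov's theorem \cite[Theorem 1.1]{gav98}, there are forms $\omega_1,\dots,\omega_\mu$ such that every polynomial form $\omega$ of weighted degree at most $m$ can be written as
$$\omega=\sum_ja_j(H)\,\omega_j+dP+Q\,dH,\qquad\deg a_j\le m/D,$$
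with polynomials $a_j,P,Q$.

Hence ${\cal A}=\bigcup_m{\cal A}_m$ is a finitely generated $\R[h]$-module. It consists of analytic functions, so it has no torsion and is therefore free. Let $Y_1,\dots,Y_r$ be a basis, where $r\le\mu$, and put
$${\cal P}_k=\Bigl\{\sum p_iY_i:\ p_i\in\R[h],\ \deg p_i\le k\Bigr\},\qquad\dim{\cal P}_k=r(k+1).$$
The $Y_i$ and the integrals of the $\omega_j$ are fixed polynomial combinations of each other. So there is a constant $c$ such that
\begin{equation}\label{filt}
{\cal P}_{k-c}\subset{\cal A}_m\subset{\cal P}_{k+c},\qquad k=[m/D].
\end{equation}

\medskip\noindent{\bf Proof of Theorem \ref{t1}.}
Let $\Delta$ be the characteristic polynomial of multiplication by $H$ in $\R[x,y]/(H_x,H_y)$. Its roots are the critical values of $H$, and $\Delta(H)\in(H_x,H_y)$. Therefore $\Delta(H)\,d\omega=dH\wedge\eta$ for some polynomial form $\eta$. By the Gelfand--Leray formula, $\Delta I'=\oint\eta\in{\cal A}$. Thus $Y$ satisfies a system (\ref{sys}).

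This system is a quotient of the Gauss--Manin system of $H$, so its singular points are regular \cite{del}. The $Y_i$ are holomorphic at $h_0$, both for an oval and for a nondegenerate center.

Put $\rho=\min_{r\le\mu}\rho_r$. By (\ref{filt}) and Theorem \ref{t2}, a nonzero element of ${\cal A}_m$ has at most $r(k+c)+\kappa$ zeroes in $|h-h_0|\le\rho d$. On the other hand, $\dim{\cal A}_m\ge r(k-c+1)$. The difference between these two numbers does not depend on $m$. $\Box$

\medskip\noindent{\bf Proof of Corollary \ref{c2}.}
By \cite[Lemma 1]{gi14}, the vector ${\bf I}=(I_0,I_1,I_2)^\top$ satisfies $({\bf A}h+{\bf B}){\bf I}'={\bf I}$ with constant matrices and ${\bf A}$ invertible. This is a Picard--Fuchs system of the form (\ref{sys}), with $r=3$, $\Delta=\det({\bf A}h+{\bf B})$ of degree three, and $q=2$. Theorem \ref{t2} applies. If $\Delta(h_0)\neq0$, then (\ref{expl}) equals $3n+8$. $\Box$

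\begin{remark}\label{r1}\rm
For an arbitrary polynomial $H$, the Abelian integrals along $\delta(h)$ span a finite-dimensional space over $\R(h)$. A basis $Y_1,\dots,Y_r$ consisting of such integrals again satisfies a regular system (\ref{sys}). So the spaces ${\cal P}_k$ are Chebyshev with bounded accuracy near every oval and every nondegenerate center. Weighted homogeneity was used only to compare them with ${\cal A}_m$ and to locate the roots of $\Delta$.
\end{remark}

\section{Zeroes of linear forms}

We now prove Theorem \ref{t2}. After an affine change of $h$ we may take $h_0=0$ and $d=4$.

For a fixed $m$, the functions $f$ form a finite-dimensional space of functions holomorphic in $|h|<4$. By compactness, the number of their zeroes in a smaller disc is bounded. So it is enough to consider $m\ge m_0$.

We keep to the following convention. The constants $C$ depend only on $r$, and the small number $t$ will be chosen depending only on $r$. The threshold $m_0$ may depend on the system, on $Y$ and on $t$. In particular, any constant depending on these data is at most $e^m$. Nothing depends on the row $p=(p_1,\dots,p_r)$. We put
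$$N=rm+\tfrac12\,q\,r(r-1),$$
and we may assume that $m\le N\le2rm$.

\subsection{The space generated by $f$}

We work on the universal cover of $0<|h|<4$. Let $X$ be a fundamental matrix of (\ref{sys}) with first column $Y$, and put $u=pX$. The entries of the row $u$ span a space $V$ which contains $f$. Let $s=\dim V\le r$.

The derivatives of $u$ are $u^{(j)}=\Delta^{-j}p^{[j]}X$, where
$$p^{[0]}=p,\qquad p^{[j+1]}=\Delta\,(p^{[j]})'-j\Delta'p^{[j]}+p^{[j]}A .$$
Thus $\deg p^{[j]}\le m+jq$. For $1\le k\le s$ we get
\begin{equation}\label{fk}
F_k:=u\wedge u'\wedge\dots\wedge u^{(k-1)}=\Delta^{-k(k-1)/2}\,P_k\,\Lambda^kX ,
\end{equation}
where $P_k$ is a polynomial vector of degree at most $N$. The coordinates of $F_k$ are the Wronskians of $k$ entries of $u$, so $P_k\not\equiv0$. We write $\|P_k\|$ for the largest of the norms $\|Q\|$ of its coordinates.

For $0\le\theta\le2\pi$ and $\tau<2$, let $D_\tau(\theta)$ be the disc of radius $\tau$ about the point $2e^{i\theta}$ of the cover. Let $\|\cdot\|_\theta$ be the norm of $L^2(D_1(\theta))$.

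\begin{proposition}\label{p1}
{\rm(i)} The Wronskian of a $\|\cdot\|_\theta$-orthonormal basis of $V$ has modulus at least $e^{-Cm}$ at some point of $D_{1/2}(\theta)$.

{\rm(ii)} $\|g\|_\theta\le e^{Cm}\|g\|_{\theta'}$ for all $g\in V$ and all $\theta,\theta'\in[0,2\pi]$.
\end{proposition}

\noindent{\bf Proof.}
(i) By (\ref{car}), there is $z_1\in D_{1/2}(\theta)$ with $|P_k(z_1)|\ge e^{-Cm}\|P_k\|$ for all $k\le s$. By (\ref{fk}), $|F_k|\le e^{Cm}|F_k(z_1)|$ on $D_{7/4}(\theta)$.

Multiply $u$ on the right by a constant unitary matrix so that the matrix with rows $u(z_1),\dots,u^{(s-1)}(z_1)$ becomes lower triangular. Let $a_1,\dots,a_s$ be the first $s$ entries of the new row. Their Wronskians satisfy $|W_k|\le|F_k|$, with equality at $z_1$. Rescale the $a_k$ successively so that $W_k(z_1)=1$. Then $|W_k|\le e^{Cm}$ on $D_{7/4}(\theta)$.

By Lemma \ref{l1}(ii), all $|W_k|$ are at least $e^{-Cm}$ on some circle about $2e^{i\theta}$ of radius between $1$ and $3/2$. Lemma \ref{l3} gives functions $y_k=a_k+\sum_{j<k}c_{jk}a_j$ bounded by $e^{Cm}$ in $D_1(\theta)$. They form a basis of $V$ whose Gram determinant is at most $e^{Cm}$ and whose Wronskian equals $1$ at $z_1$. Passing to an orthonormal basis divides the modulus of the Wronskian by the square root of the Gram determinant. This proves (i).

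(ii) Let $\|g\|_\theta=1$, and complete $g$ to an orthonormal basis. By (i) and Cauchy's estimates, the norm of $g$ in $L^2(D_{3/4}(\theta))$ is at least $e^{-Cm}$. If $|\theta-\theta'|\le1/8$, this disc lies in $D_1(\theta')$, and (ii) follows. The general case takes a bounded number of such steps. $\Box$

\subsection{A basis adapted to $f$}

The monodromy about $0$ acts on $V$ and fixes $f$. Normalize $f$ by $\|f\|_0=1$. By Schur's theorem, $V$ has a $\|\cdot\|_0$-orthonormal basis ${\bf g}=(f,g_1,\dots,g_{s-1})$ such that
$${\bf g}(he^{2\pi i})={\bf g}(h)\,T$$
with $T$ upper triangular. By Proposition \ref{p1}(ii), $\|T\|\le e^{Cm}$.

The matrix $T$ is annihilated by the characteristic polynomial of the monodromy of $X$. Fix logarithms of the roots of this polynomial, with $\log1=0$, and put $E=(2\pi i)^{-1}\log T$. The matrix $E$ is upper triangular, and its first column is zero.

By Hermite interpolation, $h^{E}$ and $h^{-E}$ are polynomials in $T$ of degree less than $r$. Their coefficients are combinations of functions $h^\alpha\log^jh$ and do not depend on $p$. Hence $\|h^{\pm E}\|\le e^{Cm}$ on any fixed compact subset of the cover.

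The row ${\bf g}h^{-E}=(f,\beta)$ is single-valued. By Proposition \ref{p1}(ii), it is bounded by $e^{Cm}$ on $|h|=2$. Since $0$ is at worst a regular singular point, $\beta$ has at most a pole there, of order bounded in terms of the system. By the maximum principle, $|f|\le e^{Cm}$ on $|h|\le2$, and $|\beta|\le e^{Cm}$ on $t^2/2\le|h|\le2$. Write
$$h^E=\begin{pmatrix}1&\ell(h)\\0&h^{E_1}\end{pmatrix},\qquad b=\beta\,h^{E_1}.$$
Then
\begin{equation}\label{split}
g_i=b_i+\ell_if,\qquad|b_i|,\ |\ell_i|\le e^{Cm}\quad\mbox{for }t^2/2\le|h|\le2 .
\end{equation}
Here and below, $\arg h$ ranges over a fixed bounded interval containing $[-\pi,3\pi]$. If $\Delta(0)\ne0$, then $E=0$, $\ell=0$, and $b_i=g_i$ is holomorphic at $0$.

For $0\le k\le s-1$ put
$$w_k=W(b_1,\dots,b_k),\qquad v_k=W(b_1,\dots,b_k,f),\qquad W=W(g_1,\dots,g_{s-1},f).$$
Thus $w_0=1$ and $v_0=f$. Let $\alpha_k$ be the sum of the first $k$ diagonal entries of $E_1$. These numbers are bounded in terms of the system. Since $E_1$ is triangular, the functions $h^{-\alpha_k}w_k$, $h^{-\alpha_k}v_k$ and $h^{-\alpha_{s-1}}W$ are single-valued.

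\subsection{The Wronskian of $V$}

Let $\Gamma$ be a positively oriented Jordan curve in ${\cal R}$ which surrounds $0$. Let $\varphi$ be the product of a power of $h$ and a function holomorphic in $0<|h|<4$. If $\varphi\ne0$ on $\Gamma$, we put
$$\ind\varphi=\operatorname{Re}\frac1{2\pi i}\oint_\Gamma\frac{\varphi'}\varphi\,dh .$$
If $\varphi=O(|h|^{-\nu})$ as $h\to0$, the argument principle gives $\ind\varphi\ge-\nu$. In particular,
\begin{equation}\label{indw}
\ind w_{s-1}\ge-\nu_1
\end{equation}
whenever this index is defined. The constant $\nu_1$ depends only on the system, and $\nu_1=0$ if $\Delta(0)\ne0$.

\begin{proposition}\label{p2}
There is a finite union $B_0$ of closed discs of total radius at most $\epsilon_0t$ such that
\begin{equation}\label{low}
|W|\ge e^{-Cm}t^N\quad\mbox{on }{\cal R}\setminus B_0 .
\end{equation}
If $\Gamma$ avoids $B_0$, then $\ind W\le N+\nu_2$. The constant $\nu_2$ depends only on the system, and $\nu_2=0$ if $\Delta(0)\ne0$.
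\end{proposition}

\noindent{\bf Proof.}
As $\dim V=s$, we have $F_s=W\xi$ with a constant vector $\xi\ne0$. Let $Q$ be a coordinate of $P_s$ with $\|Q\|=\|P_s\|$. By (\ref{fk}) and Proposition \ref{p1}(i), $|\xi|\le e^{Cm}\|Q\|$. Using (\ref{fk}) again, we get $|W|\ge e^{-Cm}|Q|/\|Q\|$ on ${\cal R}$. Now (\ref{car}) with $\epsilon=\epsilon_0t$ gives $B_0$ and (\ref{low}). It also shows that $Q\neq0$ on ${\cal R}\setminus B_0$.

Next, $Q=W\chi$, where $\chi$ is a coordinate of $\Delta^{s(s-1)/2}\,\xi\,\Lambda^s(X^{-1})$. This function is holomorphic on the cover. It is $O(|h|^{-\nu_2})$ as $h\to0$, because $X^{-1}$ has moderate growth. Hence $\ind W=\ind Q-\ind\chi\le N+\nu_2$. $\Box$

\subsection{The count of zeroes}

Let $Z$ be the number of zeroes of $f$ in $|h|\le t^2$. If $Z<N$ there is nothing to prove, so assume that $Z\ge N$.

\medskip\noindent{\it Upper estimates.}
Divide $f$ by the product of $N$ of the corresponding linear factors. The maximum principle gives $|f|\le e^{Cm}(|h|+t^2)^N$ on $|h|\le2$. Together with (\ref{split}) and Cauchy's estimates, this yields
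\begin{equation}\label{up}
|w_k|\le e^{Cm},\qquad|v_k|\le e^{Cm}|h|^N,\qquad|W-v_{s-1}|\le e^{Cm}|h|^{2N}
\end{equation}
for $t^2\le|h|\le1$. For the last inequality, expand $W$ by means of $g_i=b_i+\ell_if$. Each term other than $v_{s-1}$ has at least two columns which contain $f$.

Compare this with (\ref{low}). Since $N\ge m$ and the constants $C$ do not depend on $t$, for small $t$ we have
\begin{equation}\label{rou}
|W-v_{s-1}|\le\tfrac12|W|\quad\mbox{on }{\cal R}\setminus B_0 .
\end{equation}

\medskip\noindent{\it Lower estimates.}
Choose $z_*\in{\cal R}\setminus B_0$, and regard $b_1,\dots,b_{s-1}$ and $t^{-N}f$ as functions of $z$, where $h=z_*+tz/8$. They are bounded by $e^{Cm}$ in $|z|<6$. By (\ref{low}) and (\ref{rou}), their Wronskian at $z=0$ has modulus at least $e^{-Cm}$.

Lemma \ref{l4} applies to every ordering of these functions. So for each $k$ the annulus $t/2\le|h|\le3t$ contains a point where $|w_k|\ge e^{-Cm}$, and a point where $|v_k|\ge e^{-Cm}t^N$.

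\medskip\noindent{\it The contour.}
By these estimates and (\ref{up}), each of the $2s$ functions
$$h^{-\alpha_k}w_k,\qquad h^{-\alpha_k-N}v_k\qquad(0\le k\le s-1)$$
satisfies the assumptions of Lemma \ref{l2} with $K=Cm$. For each of them the lemma gives at most $Cm/L$ points $\zeta_j$. We form the corresponding set in (T2), with $\lambda=N/(20t)$.

Now fix $t$, depending only on $r$, so small that (\ref{rou}) holds and $Cm/L\le\epsilon_0N/20$. By Lemma \ref{l5}, there is a curve $\Gamma\subset{\cal R}$ around the origin which avoids $B_0$ and all these sets. On $\Gamma$ the functions $w_k$ and $v_k$ do not vanish, and
\begin{equation}\label{freq}
\Bigl|\frac{hw_k'}{w_k}\Bigr|<\frac N3,\qquad\Bigl|\frac{hv_k'}{v_k}-N\Bigr|<\frac N3 .
\end{equation}
Indeed, each left-hand side is at most $2t\lambda+Cm/L+|\alpha_k|$. The first two terms add up to at most $3N/20$, and $\alpha_k$ is bounded.

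\medskip\noindent{\it The argument principle.}
By (\ref{jac}), for $1\le k\le s-1$,
$$\frac{h\,v_k\,w_{k-1}}{v_{k-1}\,w_k}=\frac{hv_{k-1}'}{v_{k-1}}-\frac{hw_k'}{w_k}.$$
The right-hand side is single-valued, and by (\ref{freq}) it has positive real part on $\Gamma$. So its index is zero, which means that
$$\ind v_k-\ind w_k=\ind v_{k-1}-\ind w_{k-1}-1 .$$
When we add these equalities, all the intermediate Wronskians cancel:
$$\ind v_{s-1}=\ind f+\ind w_{s-1}-(s-1).$$

The quotient $v_{s-1}/W$ is single-valued, so (\ref{rou}) gives $\ind v_{s-1}=\ind W$. The curve $\Gamma$ surrounds the disc $|h|\le t^2$, so $\ind f\ge Z$. By (\ref{indw}) and Proposition \ref{p2},
$$Z\le N+r-1+\nu_1+\nu_2 .$$
If $\Delta(0)\ne0$, this is (\ref{expl}). Theorem \ref{t2} is proved, with $\rho_r=t^2/4$. $\Box$

\section{Lower bounds for the number of zeroes}

\noindent{\bf Proof of Corollary \ref{c1}.}
The upper bound follows from Theorem \ref{t1} and the Poincar\'e--Pontryagin theorem.

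For the lower bound, let $a_1,\dots,a_n$ be a basis of ${\cal A}_m$. The Wronskians $W_1,\dots,W_n$ are analytic and not identically zero, so none of them vanishes on some subinterval of $J$. By (\ref{jac}) and Rolle's theorem, a nonzero element of ${\cal A}_m$ has at most $n-1$ zeroes on this subinterval.

Choose a nonzero element which vanishes at $n-1$ distinct interior points of the subinterval. These zeroes must be simple. Each of them gives a hyperbolic limit cycle of (\ref{per}) for small $\varepsilon\ne0$. $\Box$

\begin{remark}\rm
The bound (\ref{expl}) can be attained. For $Y_i=e^{\lambda_ih}$ with distinct $\lambda_i$ we have $q=0$, and (\ref{expl}) is the dimension minus one. On the other hand, the constant $\kappa$ in Theorem \ref{t1} cannot in general be taken to be zero. This is shown by the additional small-amplitude limit cycles found in \cite[Theorem 5]{gi14}.
\end{remark}

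\end{document}
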